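\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\bHam}{\overline{\operatorname{Ham}}}
\newcommand{\Hameo}{\operatorname{Hameo}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\lc}{\leqslant_{\cC}}
\newcommand{\gc}{\geqslant_{\cC}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Hameomorphisms and Weyl laws in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

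\begin{document}

\begin{abstract}
On surfaces, link spectral invariants satisfy a Weyl law. As a result, the Calabi homomorphism extends to hameomorphisms, and twists with infinite Calabi invariant are not hameomorphisms. We show that these facts fail in higher dimensions. In every dimension $2n\geqslant 6$, no sequence of monotone, Hofer Lipschitz, $C^0$-continuous invariants satisfies a Weyl law, even on a small Darboux ball. In every dimension $2n\geqslant 8$, some continuous Hamiltonian with non-zero integral generates a loop, so the Calabi invariant of a hameomorphism is not well defined. In the same dimensions, the infinite twist generated by $|z|^{-2n}$ is a hameomorphism. The proofs use no Floer theory. They rest on an inequality of Milnor--Wood type between toric Hamiltonians.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $U\subset\C^n$ be an open ball centred at the origin, and let $\Ham(U)$ be its group of compactly supported Hamiltonian diffeomorphisms. The Calabi homomorphism is
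\[
\Cal:\Ham(U)\to\R,\qquad \Cal(\phi_H)=\int_0^1\!\!\int_U H_t\,\frac{\omega^n}{n!}\,dt .
\]
It is not $C^0$-continuous. Whether it survives in some form on the $C^0$-closure $\bHam(U)$ is a question that goes back to Fathi \cite{Fa80}. Oh and M\"uller \cite{OM} introduced the normal subgroup $\Hameo(U)\subset\bHam(U)$ of hameomorphisms, which are the time-one maps of continuous Hamiltonians (Definition \ref{d:hameo}). For these maps the integral above still makes sense, and the issue is whether it depends only on the map.

This is now understood on surfaces. The goal of this paper is to show that the answer changes in higher dimensions.

\subsection{The Weyl law and known results for surfaces}

Consider a sequence of functions $c_k:C_c^\infty([0,1]\times U)\to\R$ with the following properties.
\begin{itemize}
\item (monotone and Hofer Lipschitz) $c_k(H)-c_k(K)\leqslant\int_0^1\max(H_t-K_t)\,dt$.
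\item (homotopy invariance) $c_k(H)$ depends only on the class of $(\phi^t_H)$ in $\widetilde{\Ham}(U)$.
\item (locality) $\limsup_{l\to\infty}c_k(H_l)\leqslant0$ whenever the supports of the $H_l$ shrink to the origin.
\item (Weyl law) There is $v>0$ such that $c_k(H)\to\Cal(\phi_H)/v$ for every $H$.
\end{itemize}
Locality is a weak form of $C^0$-continuity. For $n=1$ the following is known.
\begin{enumerate}
\item\label{k:weyl} Such sequences exist: they are given by link spectral invariants \cite{CGHMSS1}.
\item\label{k:cal} $\Cal$ extends to $\Hameo(U)$ by the formula $\lim_m\Cal(\phi_{K_m})$, where $(K_m)$ is any sequence as in Definition \ref{d:hameo} \cite{CGHMSS1}.
\item\label{k:twist} A monotone twist with infinite Calabi invariant is not a hameomorphism \cite{CGHS}. This was the infinite twist conjecture.
\end{enumerate}
These facts underlie the finer results on $\bHam$ and $\Hameo$ proved in \cite{CGHMSS2} for genus zero, and by Mak and Trifa \cite{MT} for every genus.

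Several works point towards higher dimensions. Lagrangian links give rigidity in the product of a sphere with a small sphere \cite{MS21,PS21}. Mak, Seyfaddini and Smith \cite{MSS} have built spectral invariants for symmetric products in any dimension, with a Weyl law as one of their aims. Under extra hypotheses, $\Cal$ behaves well under $C^0$-limits in all dimensions \cite{Hum,Usher}. We know of no published result that decides (\ref{k:weyl}), (\ref{k:cal}) or (\ref{k:twist}) for any $n\geqslant2$.

\subsection{Main results in higher dimensions}

All our statements are local. By Darboux's theorem they apply inside every symplectic manifold of the given dimension. First, (\ref{k:weyl}) fails from dimension six on.

\begin{theorem}\label{t:weyl}
If $n\geqslant3$, no sequence $(c_k)$ has the four properties above.
\end{theorem}

The reason is the following flexibility statement, which is false for $n=1$.

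\begin{theorem}\label{t:order}
Let $n\geqslant3$ and $\eta>0$. There are Hamiltonians $\Theta$, $\Theta_l$ and $H_l$, supported in a fixed compact subset of $U$, such that $\Cal(\phi_\Theta)=1$, the supports of the $\Theta_l$ shrink to the origin, and
\[
\phi_\Theta=\phi_{\Theta_l}\circ\phi_{H_l},\qquad H_l\leqslant\eta .
\]
In particular, $\phi_{H_l}\to\phi_\Theta$ in the $C^0$ topology.
\end{theorem}

From dimension eight on, (\ref{k:cal}) and (\ref{k:twist}) fail as well.

\begin{theorem}\label{t:loop}
Let $n\geqslant4$. There is a uniformly convergent sequence of Hamiltonians $K_m$, supported in a fixed compact subset of $U$, whose flows converge uniformly to a loop of homeomorphisms, and such that $\Cal(\phi_{K_m})=1$ for all $m$. Thus the formula in \textup{(\ref{k:cal})} does not define a map on $\Hameo(U)$.
\end{theorem}

\begin{theorem}\label{t:twist}
Let $n\geqslant4$. Let $H$ be a function of $|z|$ which is compactly supported in $U$, smooth away from the origin, and equal to $|z|^{-2n}$ near the origin, so that $\int_UH=+\infty$. Then the time-one map of $H$, extended by $0\mapsto0$, is a hameomorphism.
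\end{theorem}

The four theorems come from one inequality. For $a>0$, define functions of $r\in[0,\infty)$ by
\begin{equation}\label{e:basic}
\chi_a=\mathbf 1_{[0,a]},\qquad \rho_a=\max(a-r,0),\qquad S_a=\tfrac12\rho_{2a}-2\rho_a,\qquad R_a=\rho_a-\tfrac{3}{2a}\rho_a^2 .
\end{equation}
A \emph{weight} is a bounded measurable function $m\geqslant0$ with compact support in $(0,\infty)$. We put $\chi[m]=\int\chi_a\,m(a)\,da$, and define $S[m]$ and $R[m]$ in the same way. We regard $f\otimes g\otimes h$ as the function $f(\pi|z_1|^2)g(\pi|z_2|^2)h(\pi|z_3|^2)$ on $\C^3$. Roughly, $F\succeq0$ means that the time-$T$ map of $F$ is generated by a non-negative Hamiltonian, up to an error $O(T^{1-\alpha})$ (Definition \ref{d:order}).

\begin{theorem}\label{t:key}
For all weights $m_1,m_2,m_3$,
\begin{align*}
S[m_1]\otimes\chi[m_2]\otimes\chi[m_3]\ \succeq\ & R[m_1]\otimes\chi[m_2]\otimes\chi[m_3]+\chi[m_1]\otimes R[m_2]\otimes\chi[m_3]\\
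&+\chi[m_1]\otimes\chi[m_2]\otimes R[m_3].
\end{align*}
\end{theorem}

Here is why the dimension matters. Both $S_a$ and $R_a$ have integral zero. Their Ruelle invariants, which for radial Hamiltonians are the values at the centre \cite{GG}, are $-a$ and $-a/2$. The term $S_a$ is the cost of exchanging two polydiscs by a non-negative Hamiltonian, and it is paid once. The term $R_a$ comes from a relation in $SL_2(\Z)$ which is extremal for the Milnor--Wood inequality \cite{Mil}, and it is gained in every complex direction. With three directions the gain exceeds the cost. By contrast, on the disc the Ruelle invariant is the second term of the Weyl law for such Hamiltonians \cite{CGHMSS2}.

\begin{remark}
With two directions the gain equals the cost, and our method gives nothing. We do not decide \textup{(\ref{k:weyl})} in dimension four, nor \textup{(\ref{k:cal})} and \textup{(\ref{k:twist})} in dimensions four and six. We also do not decide whether $\bHam(U)$ is simple, or whether $\Cal$ extends to it as an abstract homomorphism.
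\end{remark}

We use several classical devices: the commutator trick of Eliashberg and Polterovich \cite{EP}, Sikorav's trick \cite{Sik}, Traynor's disc embeddings \cite{Tr}, and the Alexander isotopy, used for the Calabi problem by Oh \cite{Oh}. The way we turn a Hamiltonian loop into an embedding resembles the squeezing construction of Eliashberg, Kim and Polterovich \cite{EKP}. Other forms of higher-dimensional flexibility appear in \cite{Guth,HK,OAI}; we do not use them.

\subsection*{Structure of the paper}

Section \ref{s:pre} fixes notation and defines the order $\succeq$. In Section \ref{s:scales} we use Theorem \ref{t:key} to compare Hamiltonians supported at different scales. Theorems \ref{t:weyl}--\ref{t:twist} are deduced in Section \ref{s:proofs}. Section \ref{s:key} contains the proof of Theorem \ref{t:key}.

\section{Preliminaries}\label{s:pre}

\subsection{Hamiltonians and hameomorphisms}

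We use the following conventions.
\begin{itemize}
\item On $\C^n$ we put $r_j=\pi|z_j|^2$. The disc $D(a)\subset\C$ is $\{r<a\}$, and $P(a)=D(a)^n$. A function of $(r_1,\dots,r_n)\in[0,\infty)^n$ is called \emph{toric}. Smooth toric functions Poisson commute.
\item Hamiltonians are smooth and compactly supported, $\|H\|$ is the supremum norm, $\iota_{X_H}\omega=dH$, and $\phi_H=\phi^1_H$. We say that $H$ \emph{generates} $\phi_H$. The flow of $r_j$ has period one.
\item The flow $\phi_H^t\phi_K^t$ has Hamiltonian $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$, and $(\phi^t_H)^{-1}$ has Hamiltonian $-H_t\circ\phi^t_H$. So upper and lower bounds on generating Hamiltonians add under composition, and are reversed by inversion. Conjugation preserves them.
\item For $s>0$ we put $H^{(s)}(z)=sH(z/\sqrt s)$. Its flow is conjugate to that of $H$ by a dilation. For toric $f$ we put $\cD_sf=s^{-n}f(\cdot/s)=(s^{-n-1}f)^{(s)}$, which has the same integral as $f$.
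\item For $\delta>0$, $\chi_a^\delta$ is a smooth non-increasing function equal to $1$ on $[0,a]$ and to $0$ on $[a+\delta,\infty)$. We put $\rho_a^\delta(r)=\int_r^\infty\chi_a^\delta$. It has slope $-1$ on $[0,a]$, and $\rho_a\leqslant\rho_a^\delta\leqslant\rho_{a+\delta}$.
\item The letters $c,C$ denote positive constants which may change from line to line.
\end{itemize}
We use freely two consequences of the theorems of Moser and Smale. Every compactly supported area-preserving diffeomorphism of an open disc is Hamiltonian. Any two smooth closed subdiscs of equal area are related by such a map.

\begin{definition}[\cite{OM}]\label{d:hameo}
A homeomorphism $\psi$ is a \textbf{hameomorphism} of $U$ if there are Hamiltonians $K_m$, supported in a fixed compact subset of $U$ and Cauchy for the norm $\int_0^1(\max K_t-\min K_t)\,dt$, whose flows converge uniformly to an isotopy of homeomorphisms ending at $\psi$.
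\end{definition}

\begin{lemma}\label{l:concat}
Let $\psi_m\in\Ham(U)$ converge uniformly to a homeomorphism $\psi$. Suppose that $\psi_{m+1}=\phi_{H_m}\psi_m$, where the $H_m$ are supported in a fixed compact set, $m^2\|H_m\|\to0$, and $\sup_td_{C^0}(\phi^t_{H_m},\Id)\to0$. Then $\psi$ is a hameomorphism. Moreover, one can take $(K_m)$ uniformly convergent, with $\phi_{K_m}=\psi_m$.
\end{lemma}

\begin{proof}
Divide $[0,1)$ into consecutive intervals of lengths comparable to $m^{-2}$. On the first interval, run an isotopy from $\Id$ to the first term of the sequence. On the following ones, run the flows of the $H_m$ in turn, reparametrized to be stationary near the ends. Let $K_m$ be obtained by stopping at $\psi_m$. The reparametrized $H_m$ has norm $O(m^2\|H_m\|)$, and $\phi^t_{H_m}\psi_m\to\psi$ uniformly in $t$.
\end{proof}

\subsection{Commutators and Sikorav's trick}

\begin{lemma}[\cite{EP}]\label{l:comm}
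A commutator of two elements of $\Ham(P(a))$ is generated by a Hamiltonian $H$ supported in $P(Ca)$ with $\|H\|\leqslant Ca$, where $C=C(n)$.
\end{lemma}

\begin{proof}
A cut-off linear Hamiltonian with such bounds generates a map $g$ which displaces $P(a)$. Then $[\phi,\psi]=[[\phi,g],\psi]$ is a product of four conjugates of $g^{\pm1}$.
\end{proof}

Replacing one factor of a product by a conjugate, or exchanging two adjacent factors, multiplies the product by one commutator. Lemma \ref{l:comm} bounds the cost of each such operation, whatever the factors are.

The next lemma is a form of Sikorav's trick; compare \cite[Lemma 4.5]{CGHMSS2}.

\begin{lemma}\label{l:spread}
Let $F$ be an autonomous Hamiltonian supported in $Y=\prod_jD(a_j)$, where $a=\max a_j$ is small. Then $\phi_F$ is generated by a Hamiltonian $H$, supported in a fixed compact subset of $U$, with
\[
\|H\|\leqslant C(\|F\|\vol Y+a),\qquad \sup_td_{C^0}(\phi_H^t,\Id)\leqslant C\sqrt a .
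\]
The constant $C$ depends only on $U$.
\end{lemma}

\begin{proof}
Translate $Y$ by the points of a box in the lattice $\prod_j10\sqrt{a_j}\,(\Z+i\Z)$ which has the origin as a corner. We obtain $N\geqslant c/\vol Y$ translates $Y_1=Y,\dots,Y_N$ in $\frac12U$, numbered so that consecutive ones are adjacent. Let $F_i$ be the corresponding translates of $F$. They have disjoint supports, and
\[
F=\frac1N\sum_{i}F_i+\sum_{i<N}\Big(1-\frac iN\Big)(F_i-F_{i+1}).
\]
The first sum has norm $\|F\|/N$, and its flow preserves each $Y_i$.

Let $E=\sum(1-i/N)F_i$, summed over odd $i<N$. Let $\sigma^t$ be an isotopy which translates $Y_i$ to $Y_{i+1}$ for all these $i$. It can be generated by cut-off linear functions of norm $O(a)$, with disjoint supports of diameter $O(\sqrt a)$. The odd terms of the second sum generate $[\phi_E,\sigma^1]$. The path $t\mapsto[\phi_E,\sigma^t]$ has a Hamiltonian of norm $O(a)$ and moves points by $O(\sqrt a)$. The even terms are treated in the same way.
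\end{proof}

\subsection{An order on toric functions}

In this subsection $n=3$.

\begin{definition}\label{d:order}
A \textbf{family} is a collection $(\phi_T)_{T\geqslant1}$, where $\phi_T=\phi_{H_T}$, the $H_T$ are supported in a polydisc independent of $T$, and $\|H_T\|\leqslant CT$. It is \textbf{non-negative} if the $H_T$ can be chosen to satisfy also $H_T\geqslant-CT^{1-\alpha}$ for some $\alpha>0$. It is \textbf{negligible} if they can be chosen with $\|H_T\|\leqslant CT^{1-\alpha}$ for some $\alpha>0$.
\end{definition}

Families form a group under termwise composition. The negligible ones form a normal subgroup, which contains all commutators by Lemma \ref{l:comm}. We write the abelian quotient additively, and put $x\succeq y$ if $x-y$ is the class of a non-negative family. Every family in such a class is then non-negative. The relation $\succeq$ is transitive and compatible with addition.

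Let $f$ be a continuous, compactly supported toric function. Choose smooth toric functions $f_T$, supported in a fixed polydisc, with $\|f_T-f\|=O(T^{-\alpha})$ for some $\alpha>0$. The class of $(\phi_{Tf_T})$ does not depend on these choices and is additive in $f$. We denote it again by $f$.

The functions $f\succeq0$ form a convex cone which is invariant under every $\cD_s$. Permuting the variables does not change the class of $f$, since a unitary map agrees on any ball with a compactly supported Hamiltonian diffeomorphism. We therefore write the class of $f\otimes g\otimes h$ as a commutative product $fgh$. In Section \ref{s:scales}, powers refer to this product.

We call a smooth toric function $f$ a \emph{model} of $F$ if $F=f\circ\psi$ for a Hamiltonian diffeomorphism $\psi$. The following is immediate from Lemma \ref{l:comm}.

\begin{lemma}\label{l:model}
Let $\phi_T$ be a product of $O(T^{1/2})$ maps $\phi_{TF_i}$, where $F_i$ has model $f_i$. The $F_i$ may depend on $T$, but all functions and conjugating isotopies are supported in a fixed polydisc. If $\sum\|f_i\|=O(1)$ and $\|\sum f_i-f\|=O(T^{-\alpha})$ for some $\alpha>0$, then $(\phi_T)$ has class $f$.\qed
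\end{lemma}

\section{Comparing different scales}\label{s:scales}

Throughout this section we assume Theorem \ref{t:key}.

\subsection{Walls}\label{ss:walls}

Put $\pi_{s,s'}=\chi_{s+s'}-\chi_s-\chi_{s'}$. Let $\cC$ be the cone of functions on $[0,\infty)$ of the form
\[
f_0+\iint m(s,s')\,\pi_{s,s'}\,ds\,ds',
\]
where $f_0\geqslant0$ is continuous, $m\geqslant0$ is bounded and measurable on $[0,\infty)^2$, and both have compact support. These functions are continuous. We write $f\lc g$ if $g-f\in\cC$.

The function $\pi_{s,s'}$ changes sign. It becomes non-negative once the two smaller discs are placed side by side in the larger one, as we now make precise.

Divide $[0,\infty)^2$ into squares $\square_i$ of side $\delta$, and let $(s,s')$ be the lower corner of $\square_i$. Choose $\psi,\psi'\in\Ham(D(s+s'+5\delta))$ which send $\overline D(s+2\delta)$ and $\overline D(s'+2\delta)$ to disjoint discs. Define the \emph{wall functions} on $\C$ by
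\begin{align*}
w_i&=\chi^\delta_{s+s'+5\delta}-\chi^\delta_{s+\delta}\circ\psi^{-1}-\chi^\delta_{s'+\delta}\circ\psi'^{-1},\\
\hat w_i&=\chi^\delta_{s+s'+6\delta}-\chi^\delta_{s}\circ\psi^{-1}-\chi^\delta_{s'}\circ\psi'^{-1}.
\end{align*}
Both take values in $[0,1]$, and $\hat w_i=1$ on $\supp w_i$. In each formula the three terms Poisson commute.

Let $w_i^0$ be the radial function obtained by omitting $\psi$ and $\psi'$ from $w_i$. For $(s,s')\in\square_i$, we have $w_i^0(r)=\pi_{s,s'}(r)$ unless one of $s$, $s'$, $s+s'$ is within $10\delta$ of $r$. Hence, for $m$ supported in a fixed compact set,
\begin{equation}\label{e:riemann}
\Big\|\sum_i\Big(\iint_{\square_i}m\Big)w_i^0-\iint m\,\pi_{s,s'}\Big\|\leqslant C\delta\|m\| .
\end{equation}
The same estimate holds for $\hat w_i$.

\begin{lemma}\label{l:cone}
If $f,g,h\in\cC$, then $fgh\succeq0$.
\end{lemma}

\begin{proof}
Take $\delta=T^{-1/12}$. By \eqref{e:riemann}, each of $f,g,h$ is within $O(\delta)$ of a non-negative combination of one smooth non-negative function and $O(\delta^{-2})$ functions $w_i^0$. The coefficients have bounded sum. Expand the tensor product, replace each $w_i^0$ by $w_i$, and compose the time-$T$ maps of the resulting $O(\delta^{-6})$ non-negative functions. This gives a non-negative family.

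Each of these functions is a sum of at most $27$ commuting terms. Each term is a toric function composed with a product of Hamiltonian diffeomorphisms of the three factors, and such a product can be cut off outside a fixed polydisc. By Lemma \ref{l:model}, the family has class $fgh$.
\end{proof}

Thus products of elements of $\cC$ are monotone in each factor. Now put
\[
W_a=\int_0^a\pi_{s,a-s}\,ds=a\chi_a-2\rho_a,\qquad u_a=\frac{2\rho_a}{a^2}.
\]
For bounded, compactly supported $m\geqslant0$, we have $\int m(a)W_a\,da\in\cC$. Since $\rho_a=\int_0^a\chi_s\,ds$, direct computation gives
\begin{equation}\label{e:ident}
u_b-u_a=2\int_a^b\frac{W_s}{s^3}\,ds,\quad S_a=a^2(u_{2a}-u_a),\quad R_a=\frac1a\int_0^aW_s\,ds,\quad \frac{\chi_a}{a}=u_a+\frac{W_a}{a^2}.
\end{equation}
So $0\lc u_a\lc u_b$ for $a\leqslant b$, and $\chi[m],R[m],S[m]\in\cC$ for every weight $m$. We also get $\int_A^Ba^{-2}\chi_a\,da=\int_A^Bu_a\frac{da}a+\frac12(u_B-u_A)$, and hence
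\begin{equation}\label{e:chi}
\log(B/A)\,u_A\lc\int_A^B\frac{\chi_a}{a^2}\,da\lc\big(\log(B/A)+\tfrac12\big)u_B .
\end{equation}

\begin{lemma}\label{l:zero}
Let $h$ be smooth on $[0,\infty)$, supported in $[0,1)$, with $\int h=0$. Then $h=\int_0^1m(a)W_a\,da$, where $m(a)=-a^{-3}\int_0^as^2h''(s)\,ds$ is bounded by $\|h''\|$.
\end{lemma}

\begin{proof}
We have $h=\int_0^1h''(a)\rho_a\,da=\int_0^1N'(a)u_a\,da$, where $N(a)=\frac12\int_0^as^2h''$. Here $N(a)=O(a^3)$ and $N(1)=\int h=0$. Integrate by parts and use \eqref{e:ident}.
\end{proof}

\subsection{A contraction between scales}

We apply Theorem \ref{t:key} twice, to polydiscs with two long sides and one short side. The first time, the gains in the long directions almost cancel the cost. The second time, an exchange in the short direction pays for what remains.

\begin{prop}\label{p:contr}
There is $\lambda\geqslant16$ such that $G=u_\lambda^3-u_1^3$ satisfies $G\preceq\frac12\cD_\lambda G$.
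\end{prop}

\begin{proof}
Let $\lambda=4L$ be a large power of $4$, and let $e>0$. Consider the weights
\[
m=a^{-2}\mathbf 1_{[1,L]},\qquad m'=11a^{-2}\mathbf 1_{[2L,4L]},\qquad m_e=e^{-3}\mathbf 1_{[e,2e]},
\]
and put $V=\chi[m]$.

By \eqref{e:ident}, the coefficient of $W_s\,ds$ in $S[m]$ is $2s^{-3}\,|[s/2,s]\cap[1,L]|$. This is at most $s^{-2}$ on $[1,2L]$ and vanishes elsewhere. The coefficient in $2R[m]$ is non-negative, and equals $s^{-2}-L^{-2}$ on $[1,L]$. On $[0,2L]$, the coefficient in $R[m']$ is $11\int_{2L}^{4L}a^{-3}da\geqslant L^{-2}$. Therefore
\begin{equation}\label{e:cancel}
S[m]-2R[m]\lc L^{-2}\int_0^{2L}W_s\,ds\lc R[m'].
\end{equation}

Apply Theorem \ref{t:key} to $(m,m,m_e)$, then use \eqref{e:cancel}, then apply Theorem \ref{t:key} to $(m_e,m',m)$. In the last step, discard two terms which are non-negative by Lemma \ref{l:cone}. We obtain
\begin{equation}\label{e:chain}
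V^2R[m_e]\ \preceq\ (S[m]-2R[m])\,V\chi[m_e]\ \preceq\ R[m']\,V\chi[m_e]\ \preceq\ \chi[m']\,V\,S[m_e].
\end{equation}
By \eqref{e:chi}, $(\log L)u_1\lc V\lc(\log L+\frac12)u_\lambda$ and $\chi[m']\lc14u_\lambda$. By \eqref{e:ident},
\[
R[m_e]\gc\frac{\log2}{e^{3}}\int_{e/4}^eW_s\,ds\gc\frac{\log 2}{128}(u_e-u_{e/4}),\qquad S[m_e]\lc\tfrac73(u_{4e}-u_e).
\]
The left side of \eqref{e:chain} carries two factors $\log L$, and the right side only one. So for $L$ large, independently of $e$,
\[
u_1^2(u_e-u_{e/4})\preceq\tfrac19\,u_\lambda^2(u_{4e}-u_e).
\]
Sum over $e=1,\frac14,\dots,\frac4\lambda$ and use Lemma \ref{l:cone} on both sides:
\[
u_1^3-u_{1/\lambda}^3\preceq3u_1^2(u_1-u_{1/\lambda})\preceq\tfrac13u_\lambda^2(u_4-u_{4/\lambda})\preceq\tfrac13(u_\lambda^3-u_{1/\lambda}^3).
\]
This says that $\cD_{1/\lambda}G\preceq\frac13(G+\cD_{1/\lambda}G)$, so $\cD_{1/\lambda}G\preceq\frac12G$. Apply $\cD_\lambda$.
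\end{proof}

Fix such a $\lambda$. Let $m_*=\mathbf 1_{[2,3]}$, so that $\chi[m_*]=1$ on $[0,2]$, and put
\[
Q=\Big(\int_0^2W_s\,ds\Big)\chi[m_*]^2 .
\]
By \eqref{e:ident}, Lemma \ref{l:cone} and Theorem \ref{t:key},
\begin{equation}\label{e:Q}
Q\preceq3R[m_*]\chi[m_*]^2\preceq3S[m_*]\chi[m_*]^2\preceq C(u_\lambda-u_1)u_\lambda^2\preceq CG .
\end{equation}

\begin{prop}\label{p:decay}
Let $(\phi_T)$ be a family whose class is $\preceq cQ$ for some $c>0$. Then there are $C$ and $\Lambda\geqslant\lambda$ with the following property. For all $j\geqslant1$ and $T\geqslant\Lambda^j$, the map $\phi_T$ is generated by a Hamiltonian $H$ supported in $P(C\lambda^j)$ with
\[
-CT\leqslant H\leqslant C(2\lambda^3)^{-j}T .
\]
\end{prop}

\begin{proof}
By \eqref{e:Q}, the class of $(\phi_T)$ is $\preceq G'$ for some positive multiple $G'$ of $G$. By Proposition \ref{p:contr}, $E=\frac12\cD_\lambda G'-G'\succeq0$. We have
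\begin{equation}\label{e:tele}
G'+\sum_{0\leqslant i<j}2^{-i}\cD_{\lambda^i}E=2^{-j}\cD_{\lambda^j}G'.
\end{equation}
Choose smooth approximations $E_T$, $G'_T$, and an exponent $\alpha\leqslant\frac12$ which works both for these approximations and for the non-negative families $(\phi_{TE_T})$ and $(\phi_{TG'_T}\phi_T^{-1})$.

Let $\Lambda=(2\lambda^4)^{1/\alpha}$. For $i<j$, put $T_i=(2\lambda^4)^{-i}T\geqslant1$ and $F_i=(T_iE_{T_i})^{(\lambda^i)}$. Note that $\lambda^iT_i^{1-\alpha}\leqslant\lambda^{-i}T^{1-\alpha}$. Hence $F_i$ is within $C\lambda^{-i}T^{1-\alpha}$ of $2^{-i}T\cD_{\lambda^i}E$. For the same reason, $\phi_{F_i}$ is generated by a Hamiltonian supported in $P(C\lambda^i)$ with values in $[-C\lambda^{-i}T^{1-\alpha},C\lambda^{-i}T]$.

By \eqref{e:tele}, the toric function $F=TG'_T+\sum_iF_i$ has norm at most $C((2\lambda^3)^{-j}T+T^{1-\alpha})$. Finally,
\[
\phi_T=\big(\phi_{TG'_T}\phi_T^{-1}\big)^{-1}\,\phi_F\prod_{i<j}\phi_{F_i}^{-1}.
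\]
Add the bounds for these factors, and use $T^{-\alpha}\leqslant(2\lambda^3)^{-j}$.
\end{proof}

The upper bound on $H$, multiplied by the volume of $P(C\lambda^j)$, is $O(2^{-j}T)$. This gain is what we use below.

\subsection{Packing walls in dimension eight}

Proposition \ref{p:decay} controls $H$ well on one side only. With one more complex variable it becomes a packing statement, and packings give two-sided bounds. In this subsection $1/\delta$ is an integer, and $i$ runs over the $\delta^{-2}$ squares $\square_i\subset[0,1]^2$.

\begin{prop}\label{p:pack}
There are $C,\Gamma>1$ such that for every large $j$ one can find $\delta\leqslant2^{-j}$, an integer $M\geqslant1$, a polydisc $Y\subset P(\Gamma^j)\subset\C^4$, and maps $\Psi_{i,\nu}\in\Ham(P(\Gamma^j))$, $1\leqslant\nu\leqslant M$, with the following properties.
\begin{itemize}
\item The sets $\Psi_{i,\nu}(\supp w_i\times\overline D(1)^3)$ are pairwise disjoint and lie in $Y$.
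\item $M\delta^{-2}\leqslant\Gamma^j$ and $\vol Y\leqslant C2^{-j}M\delta^{-2}$.
\end{itemize}
\end{prop}

\begin{proof}
For $T\geqslant1$, let $\delta=1/\lceil T^{1/4}\rceil$. Choose smooth functions $0\leqslant\tau_i\leqslant2\delta^{-2}$ of integral one, each positive on an interval, with disjoint supports in $(0,1)$. On $\C^3$, put
\[
F_t=T\delta^2\sum_i\tau_i(t)\;\hat w_i\otimes\chi_1^1\otimes\chi_1^1 .
\]
Then $0\leqslant F\leqslant2T$. By Lemma \ref{l:model} and \eqref{e:riemann}, the family $(\phi_F)$ has the class of $\big(\iint_{[0,1]^2}\pi_{s,s'}\big)\otimes\chi^1_1\otimes\chi_1^1$. This class is $\preceq Q$ by Lemma \ref{l:cone}.

Apply Proposition \ref{p:decay} with $T=\Lambda^j$, so that $\delta\leqslant2^{-j}$. We get $H$ with $\phi_H=\phi_F$, where $F$ and $H$ are supported in $P=P(C\lambda^j)\subset\C^3$, and
\[
\|H\|\leqslant CT,\qquad H+1\leqslant h:=C(2\lambda^3)^{-j}T .
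\]
After reparametrizing and changing $C$, we may assume that $H$ vanishes for $t$ near $0$ and $1$. Put $B=\|F\|+\|H\|+h=O(T)$.

\smallskip
\emph{Step 1: lowering a graph.} The loop $\ell_t=\phi_H^t(\phi_F^t)^{-1}$ has Hamiltonian $L_t=H_t-F_t\circ\ell_t^{-1}$. Equip $P\times\R\times\R/\Z$ with $\omega+dp\wedge dt$. The suspension
\[
\Sigma_1(z,p,t)=\big(\ell_t(z),\,p+L_t(\ell_t(z)),\,t\big)
\]
is symplectic. It maps the graph $\{p=p_0+F_t(z)\}$ to the graph $\{p=p_0+H_t(z)\}$.

Let $\Sigma_s$ be the suspension of the loop generated by $L^{(s)}$. It changes $p$ by at most $sB$. Fix $s_0<1/B$. Then $\Sigma_{s_0}^{-1}\Sigma_s$, for $s_0\leqslant s\leqslant1$, is a symplectic isotopy starting at the identity. It is stationary for $z$ near $\partial P$. That region is connected and carries the first homology, so the isotopy has a Hamiltonian which vanishes there.

For $p_0\geqslant5B$, multiply this Hamiltonian by a function of $p$ which equals $1$ for $|p-p_0|\leqslant3B$ and is supported in $|p-p_0|<4B$. The motion of the graph of $p_0+F$ is unchanged. Identify $(p,t)$ with the symplectic polar coordinates of $z_4$. We obtain $\Phi_{p_0}\in\Ham(P\times D(p_0+4B))$ which maps that graph into $\{p<p_0+h\}$.

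The set $\{p\geqslant p_0+h\}$ is connected, misses the image of the graph, and contains the region of large $p$, where $\Phi_{p_0}$ is the identity. So it lies in the image of the upper side of the graph. That is,
\begin{equation}\label{e:lower}
\Phi_{p_0}\big(\{z\in P,\ p<p_0+F_t(z)\}\big)\subset P\times D(p_0+h).
\end{equation}

\smallskip
\emph{Step 2: iteration.} Let $k=\lceil B/h\rceil$ and $p_l=5B+lh$. The set $\Omega_l=\{p_l<p<p_l+F_t(z)\}$ is disjoint from $P\times D(p_l)$. By \eqref{e:lower}, $\Phi_{p_l}$ maps the union of these two sets into $P\times D(p_{l+1})$. Hence the $k$ sets
\[
\Phi_{p_{k-1}}\circ\dots\circ\Phi_{p_l}(\Omega_l),\qquad 0\leqslant l<k,
\]
are pairwise disjoint and lie in $Y=P\times D(7B)$.

Since $\hat w_i=1$ on $\supp w_i$, the set $\Omega_l$ contains the pairwise disjoint sets $\supp w_i\times\overline D(1)^2\times\Delta_{i,l}$, where $\Delta_{i,l}=\{0<p-p_l<T\delta^2\tau_i(t)\}$. Each $\Delta_{i,l}$ is an open disc of area $T\delta^2$. It contains $\lfloor T\delta^2/2\rfloor$ disjoint images of $\overline D(1)$ under elements of $\Ham(D(11B))$. Extend these elements to $\C^4$ by cutting off their Hamiltonians outside $P$, and compose with $\Phi_{p_{k-1}}\circ\dots\circ\Phi_{p_l}$.

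This gives the maps $\Psi_{i,\nu}$, with $M=k\lfloor T\delta^2/2\rfloor\geqslant BT\delta^2/4h$. Therefore
\[
\frac{\vol Y}{M\delta^{-2}}\leqslant C\lambda^{3j}\,\frac hT\leqslant C2^{-j}.
\]
Finally, $\lambda^j$, $B$ and $M\delta^{-2}$ are all $O(T^2)$, so we may take $\Gamma=\Lambda^3$.
\end{proof}

\begin{prop}\label{p:hofer}
Let $n\geqslant4$, and let $F$ be a smooth toric function supported in $P(1)$ with $\int F=0$. There are $c,C>0$ such that, for small $\epsilon$, the map $\phi_{\cD_\epsilon F}$ is generated by a Hamiltonian $H$, supported in a fixed compact subset of $U$, with
\[
\|H\|\leqslant C\epsilon^c,\qquad\sup_td_{C^0}(\phi_H^t,\Id)\leqslant C\epsilon^c .
\]
\end{prop}

\begin{proof}
Let $\beta$ be smooth, supported in $[0,1)$, with integral one, and put $I_lF=\beta(r_l)\int F\,dr_l$. Then $F=\sum_l(1-I_l)I_1\cdots I_{l-1}F$, and the $l$-th term has integral zero in $r_l$. So we may assume that $\int F\,dr_1=0$ identically. By Lemma \ref{l:zero},
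\[
F=\int_0^1W_a\otimes f_a\,da=\iint_{[0,1]^2}\pi_{s,s'}\otimes f_{s+s'}\,ds\,ds'.
\]
Here the $f_a$ are smooth toric functions of $(z_2,\dots,z_n)$, uniformly bounded and supported in $D(1)^{n-1}$, and $f_a=0$ for $a>1$.

Take the data of Proposition \ref{p:pack} for a large $j$. If $n>4$, extend the $\Psi_{i,\nu}$ to $\C^n$ by cutting off their Hamiltonians outside $\overline D(1)^{n-4}$. Put $g_i=\iint_{\square_i}f_{s+s'}$, so that $\|g_i\|\leqslant C\delta^2$, and define
\[
F'=F-\sum_iw_i^0\otimes g_i,\qquad F''=\frac1M\sum_{i,\nu}(w_i\otimes g_i)\circ\Psi_{i,\nu}^{-1}.
\]
By \eqref{e:riemann}, $\|F'\|\leqslant C2^{-j}$, and $F'$ is supported in $P(3)$. The terms of $F''$ have disjoint supports in $Y'=Y\times D(1)^{n-4}$. Hence
\[
\|F''\|\vol Y'\leqslant C\delta^2M^{-1}\vol Y\leqslant C2^{-j}.
\]

For any $\tau>0$ we have $\phi_{\tau F}=\phi_{\tau F'}\prod_i\phi_{\tau w_i^0\otimes g_i}$. Replacing every $w_i^0$ by $w_i$ costs $O(\delta^{-2})$ commutators. Now write the $i$-th factor as the product of $M$ copies of $\phi_{\tau w_i\otimes g_i/M}$, and conjugate the $\nu$-th copy by $\Psi_{i,\nu}$. This costs $M\delta^{-2}$ more commutators. So $\phi_{\tau F}$ is the product of $\phi_{\tau F'}\phi_{\tau F''}$ with $O(\Gamma^j)$ commutators in $\Ham(P(\Gamma^j))$.

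Take $\tau=\epsilon^{-n-1}$ and rescale by $\epsilon$. Let $j$ be the largest integer with $\Gamma^{2j}\leqslant\epsilon^{-1/2}$. By Lemma \ref{l:comm}, the rescaled commutators together are generated by a Hamiltonian of norm $O(\epsilon^{1/2})$ supported in $P(C\epsilon^{1/2})$. The operator $\cD_\epsilon$ preserves the product of the norm of a function with the volume of a polydisc containing its support. So Lemma \ref{l:spread}, applied to $\cD_\epsilon F'$ and $\cD_\epsilon F''$, gives Hamiltonians of norm $O(2^{-j}+\epsilon^{1/2})$ whose flows move points by $O(\epsilon^{1/4})$. Compose these three isotopies.
\end{proof}

\section{The Weyl law, the Calabi homomorphism and infinite twists}\label{s:proofs}

Fix a smooth function $\beta\geqslant0$ supported in $[0,1)$ with integral one. In the first three subsections we put
\[
\Theta_l=\cD_{2^{-l}}(\beta^{\otimes n}),\qquad F=\Theta_0-\Theta_1 .
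\]
Then $\Cal(\phi_{\Theta_l})=1$ and $\Theta_l-\Theta_{l+1}=\cD_{2^{-l}}F$.

\subsection{Proof of Theorem \ref{t:order}}

We claim that, for small $\epsilon$, the map $\phi_{\cD_\epsilon F}$ is generated by a Hamiltonian which is at most $C\epsilon^c$ and is supported in a fixed compact subset of $U$. For $n\geqslant4$ this follows from Proposition \ref{p:hofer}.

Let $n=3$. Then $F$ is a sum of three tensor products. Each has one factor $\beta-2\beta(2\,\cdot)$, which is $\lc C\int_0^2W_s\,ds$ by Lemma \ref{l:zero}. Its other two factors lie between $0$ and $C\chi[m_*]$. By Lemma \ref{l:cone}, $F\preceq CQ$.

Apply Proposition \ref{p:decay} to the family $(\phi_{TF})$, with $T=\epsilon^{-4}$ and with the largest $j$ such that $\Lambda^j\leqslant\epsilon^{-1/2}$. Then rescale by $\epsilon$. We find that $\phi_{\cD_\epsilon F}=\phi_H$, where $H$ is supported in $P(C\epsilon\lambda^j)$ and $H\leqslant C2^{-j}(\epsilon\lambda^j)^{-3}$.

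Choose an autonomous function $B\geqslant\max(H,0)$ with the same upper bound, supported in $P(2C\epsilon\lambda^j)$. The map $\phi_B^{-1}\phi_H$ is generated by $(H-B)\circ\phi_B^t\leqslant0$. By Lemma \ref{l:spread}, $\phi_B$ is generated by a Hamiltonian of norm $O(2^{-j}+\epsilon^{1/2})$. This proves the claim.

For $k$ large and $l>k$, the map $\phi_{\Theta_k-\Theta_l}=\prod_{k\leqslant i<l}\phi_{\cD_{2^{-i}}F}$ is therefore generated by a Hamiltonian $H_l\leqslant C2^{-ck}$. Choose $k$ so that this bound is at most $\eta$, and put $\Theta=\Theta_k$.\qed

\subsection{Proof of Theorem \ref{t:weyl}}

Suppose that $(c_k)$ exists. We first check that $c_k(H)$ depends only on $\phi_H$. If $\phi_H=\phi_K$, then $H=K\#L$, where $L$ generates a loop. By homotopy invariance, $c_k(H)=c_k(K\#L^{(s)})$ for $0<s\leqslant1$. This differs from $c_k(K)$ by at most $s\|L\|$, so $c_k(H)=c_k(K)$.

Now use Theorem \ref{t:order} with $\eta<1/v$. We have
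\[
c_k(\Theta)=c_k(\Theta_l\#H_l)\leqslant c_k(\Theta_l)+\eta .
\]
Letting $l\to\infty$, locality gives $c_k(\Theta)\leqslant\eta$ for every $k$. The Weyl law gives $c_k(\Theta)\to1/v$, a contradiction.\qed

\subsection{Proof of Theorem \ref{t:loop}}

Put $\psi_m=\phi_{\Theta_m}$ for large $m$. These maps have Calabi invariant one and converge uniformly to the identity. We have $\psi_{m+1}\psi_m^{-1}=\phi_{-\cD_{2^{-m}}F}$. By Proposition \ref{p:hofer}, this map is generated by a Hamiltonian of norm $O(2^{-cm})$ whose flow moves points by $O(2^{-cm})$. Lemma \ref{l:concat} provides the $K_m$. The formula in (\ref{k:cal}) would give the identity the value $1$ from this sequence, and the value $0$ from the zero sequence.\qed

\subsection{Proof of Theorem \ref{t:twist}}

Let $s=r_1+\dots+r_n$. Let $\zeta$ be smooth, equal to $1$ near $0$, and supported in $[0,1)$. This time we put
\[
\Theta_l=|z|^{-2n}\big(\zeta(2^ls)-\zeta(2^{l+1}s)\big)=\cD_{2^{-l}}\Theta_0,\qquad F=\Theta_0-\Theta_1 .
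\]
Then $F$ is smooth and toric, and $\int F=0$. For $k$ large, $H=H_0+\sum_{l\geqslant k}\Theta_l$, where $H_0$ is a smooth radial function supported in $U$.

For $m\geqslant k$, let $\psi_m$ be the time-one map of $H_0+\sum_{l=k}^m(\Theta_l-\Theta_m)$. It preserves $s$ and agrees with the twist on $\{s\geqslant2^{-m}\}$. So $\psi_m$ converges uniformly to the twist. Moreover,
\[
\psi_{m+1}\psi_m^{-1}=\big(\phi_{\cD_{2^{-m}}F}\big)^{m+1-k}.
\]
By Proposition \ref{p:hofer}, this map is generated by a Hamiltonian of norm $O(m2^{-cm})$ whose flow moves points by $O(m2^{-cm})$. Lemma \ref{l:concat} concludes the proof.\qed

\section{The Milnor--Wood type inequality}\label{s:key}

This section proves Theorem \ref{t:key}, using only Section \ref{s:pre}. The parameter $\mathbf a=(a_1,a_2,a_3)$ ranges over a compact subset of $(0,\infty)^3$, and $\delta$ is small. Constants do not depend on $\mathbf a$ or $\delta$, and everything in $\C^3$ is supported in a fixed polydisc. We write $P_{\mathbf a}=D(a_1)\times D(a_2)\times D(a_3)$.

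\subsection{Exchanging two polydiscs}

Following Traynor \cite{Tr}, we choose an area-preserving embedding $\iota$ of $\overline D(a_1+\delta)$ into the open upper half plane such that
\begin{equation}\label{e:traynor}
r\circ\iota\leqslant2r+\delta .
\end{equation}
To construct it, take strictly nested smooth closed discs of areas $i\delta/4$, the $i$-th one lying in the open upper half of $D((i+1)\delta/2)$. By Moser's theorem, we can map each $\overline D(i\delta/4)$ onto the $i$-th disc. The embedding $\iota$ is the restriction of a Hamiltonian diffeomorphism of a fixed disc.

Let $\sigma(z)=(-z_1,z_2,z_3)$. Consider the two disjoint polydiscs $P_+=(\iota\times\Id)(P_{\mathbf a})$ and $P_-=\sigma(P_+)$. For $\phi\in\Ham(P_{\mathbf a})$, let $\phi_+$ be its transplant to $P_+$, and let $\phi_-=\sigma\phi_+\sigma$. Both are conjugate to $\phi$.

Let $k$ be the even function on $\C$ which equals $\rho_{a_1}^\delta\circ\iota^{-1}$ on the image of $\iota$ and vanishes on the rest of the upper half plane. Put
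\[
G_0=\tfrac12\rho^\delta_{2a_1+3\delta}\otimes\chi^\delta_{a_2+\delta}\otimes\chi^\delta_{a_3+\delta},\qquad G_1=k\otimes\chi^\delta_{a_2}\otimes\chi^\delta_{a_3}.
\]

\begin{lemma}\label{l:swap}
For $\phi,\psi\in\Ham(P_{\mathbf a})$ and every integer $N\geqslant0$, the map
\begin{equation}\label{e:swap}
(\phi\psi)_+^N\,(\psi\phi)_-^N\;\phi_{2NG_0}\,\phi_{-2NG_1}\;\phi_+^{-2N}\,\psi_-^{-2N}
\end{equation}
is generated by a Hamiltonian with values in $[0,CN]$.
\end{lemma}

\begin{proof}
By \eqref{e:traynor}, at the point $\iota(z)$ we have $\frac12\rho^\delta_{2a_1+3\delta}\geqslant a_1+\delta-r(z)\geqslant k$. Hence $G_0\geqslant G_1$. The map $g=\phi_{G_0}\phi_{G_1}^{-1}$ is generated by $(G_0-G_1)\circ\phi_{G_0}^{-t}$, which takes values in $[0,C]$.

On $\supp G_1$, the map $\phi_{G_0}$ is the half turn $\sigma$. So it preserves $G_1$ and commutes with $\phi_{G_1}$. On $P_+\cup P_-$, the map $\phi_{G_1}$ is a full turn, hence the identity. So $g=\sigma$ on $P_+\cup P_-$. It follows that
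\[
(\phi_+\psi_-g)^2=(\phi\psi)_+(\psi\phi)_-\,g^2,
\]
where the three factors on the right commute. Thus \eqref{e:swap} equals $(\phi_+\psi_-g)^{2N}(\phi_+\psi_-)^{-2N}$, which is a product of $2N$ conjugates of $g$.
\end{proof}

\subsection{A relation on the disc}

Let $q=\frac12\rho_1^2$, so that $R_a=(\rho_1-3q)^{(a)}$. We call an element of $\Ham(D(1))$ \emph{small} if it is generated by a Hamiltonian of norm $O(\delta)$ supported in $D(1)$. The next lemma is a smoothing of the linear action of a congruence subgroup on the quotient of the torus by $\pm1$.

\begin{lemma}\label{l:pillow}
There are autonomous Hamiltonians $F_i=f_i\circ\psi_i$, $i=1,2,3$, on $D(1)$, with $f_i$ radial and $\psi_i\in\Ham(D(1))$, such that $\phi_{F_1}\phi_{F_2}\phi_{F_3}$ is small and
\[
\|f_1-q\|,\quad\|f_2-q\|,\quad\|f_3-(q-\rho_1)\|\qquad\text{are }O(\delta).
\]
\end{lemma}

\begin{proof}
Equip $\mathbb T=\R^2/\Z^2$ with the form $2\,dx\wedge dy$. The quotient $\mathbb T/\pm1$ is a sphere of area one with four cone points. Near each cone point, we use the area-preserving chart which doubles the polar angle. These charts commute with dilations.

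Let $o$ be the image of $0$. We identify the complement of $o$ with $D(1)$, preserving area, in such a way that near $o$ the area coordinate $r'$ of the chart is $1-r$. An even Hamiltonian on $\mathbb T$ which vanishes near the four $2$-torsion points then defines a Hamiltonian on $D(1)$.

Let
\[
X_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\quad J_1=I,\quad J_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad J_3=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad X_i=J_iX_1J_i^{-1}.
\]
The $X_i$ fix the four $2$-torsion points, and $X_1X_2X_3=-I$.

Let $b$ be an even bump function, equal to $1$ near $0$ and supported in $(-1,1)$. Let $\xi$ and $\eta$ be the signed distances from $x$ and $y$ to $\frac12\Z$. Put
\[
h=-2\eta^2\,b(\eta/\delta),\qquad \tilde h=h\cdot b(\xi/\delta),\qquad X_i^\delta=J_i\,X_1\phi_{\tilde h}\,J_i^{-1}.
\]
Near the four points, $\phi_{\tilde h}=X_1^{-1}$. So the $X_i^\delta$ descend to elements of $\Ham(D(1))$.

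\smallskip
\emph{Step 1: each $X_i^\delta$ is nearly radial.} The map $\phi_h^{-1}\phi_{\tilde h}$ is generated by $(\tilde h-h)\circ\phi_h^t$. This Hamiltonian is even, has norm $O(\delta^2)$, and vanishes near the four points. So the map is small.

On the annulus $\{0<y<\frac12\}$, the map $X_1\phi_h$ is the time-one map of $2y^2+h(y)$. In $D(1)$, the circle at height $y$ bounds a disc of area $1-2y$. Define $f$ by $f(1-2y)=2y^2+h(y)$. Then $\|f-q\|=O(\delta^2)$, $f$ vanishes near $1$, and $f(r)=\frac12-r$ near $0$. In particular, $X_1\phi_h$ is supported in a compact subannulus.

By Moser's theorem, there is $\psi_1\in\Ham(D(1))$ with $r\circ\psi_1=1-2y$ on a slightly larger compact subannulus. Then $X_1\phi_h=\phi_{f\circ\psi_1}$. The same argument applies after conjugating by $J_i$. So $X_i^\delta$ is the product of $\phi_{f\circ\psi_i}$ and a small map.

\smallskip
\emph{Step 2: the product.} Since $X_1X_2X_3=-I$, the product $X_1^\delta X_2^\delta X_3^\delta$ descends to a map supported near the four cone points. In each chart, it is conjugate by the dilation of ratio $\delta$ to a compactly supported area-preserving diffeomorphism $w$ of $\C\setminus\{0\}$ which does not depend on $\delta$. Since $w\in\Ham(\C)$, the pieces at the three cone points other than $o$ are small.

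At $o$, we use that a compactly supported area-preserving diffeomorphism of an open annulus is determined, modulo Hamiltonian diffeomorphisms, by its twisting number and its flux. So $w=\phi_ew'$, where $w'\in\Ham(\C\setminus\{0\})$, and $e$ is a function of $r'$ which vanishes for large $r'$ and equals $e_0-lr'$ near $0$, with $l\in\Z$. The rescaled $w'$ is small. The rescaled $\phi_e$ is the time-one map of
\[
e^{(\delta^2)}(1-r)-\delta^2e_0+l(1-r).
\]
This function is compactly supported in $D(1)$ and is within $O(\delta^2)$ of $l\rho_1$.

Let $\tilde\rho=\rho^\epsilon_{1-2\epsilon}$, where $\epsilon\leqslant\delta$ is so small that $\psi_3$ is supported in $D(1-2\epsilon)$. Then $X_1^\delta X_2^\delta X_3^\delta$ is the product of $\phi_{l\tilde\rho}$ and a small map. Also $\phi_{l\tilde\rho}=\phi_{l\tilde\rho\circ\psi_3}$, because $\phi_{l\tilde\rho}$ is the identity on $D(1-2\epsilon)$.

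Put $f_1=f_2=f$ and $f_3=f-l\tilde\rho$. Then $\phi_{F_1}\phi_{F_2}\phi_{F_3}$ is small. Its Calabi invariant is $3\cdot\frac16-\frac l2+O(\delta)$, and must be $O(\delta)$. Hence $l=1$.
\end{proof}

\subsection{Lifting the relation to a polydisc}

Multiplying Hamiltonians by a cut-off function of other variables destroys relations between their time-one maps. We rescale them instead. Put
\[
s=\delta+(a_1-4\delta)\,\chi^\delta_{a_2-3\delta}(r_2)\,\chi^\delta_{a_3-3\delta}(r_3),\qquad\kappa=\chi^\delta_{a_2-2\delta}(r_2)\,\chi^\delta_{a_3-2\delta}(r_3).
\]
For a Hamiltonian $H$ on $D(1)$, its \emph{lift in the first direction} is
\[
\widehat H^{1}(z_1,z_2,z_3)=\kappa\cdot H^{(s)}(z_1).
\]
It is supported in $P_{\mathbf a}\cap\{r_1<a_1-3\delta\}$, and $\|\widehat H^1\|\leqslant C\|H\|$. We define $\widehat H^2$ and $\widehat H^3$ by permuting the indices.

\begin{lemma}\label{l:lift}
\begin{enumerate}
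\item[(a)] Lifts in different directions Poisson commute.
\item[(b)] If $F=f\circ\psi$ with $f$ radial and $\psi\in\Ham(D(1))$, then $\widehat f^{\,j}$ is a model of $\widehat F^j$.
\item[(c)] If $\phi_{H_1}\cdots\phi_{H_l}=\Id$, then $\phi_{\widehat H^j_1}\cdots\phi_{\widehat H^j_l}$ is generated by a Hamiltonian of norm at most $\delta\sum\|H_i\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The supports of $\widehat H^1$ and $\widehat K^2$ meet only where $r_1<a_1-3\delta$ and $r_2<a_2-3\delta$. On that open set, the first function depends only on $(z_1,r_3)$, and the second only on $(z_2,r_3)$.

For (b) and (c), take $j=1$. The flow of $H^{(s)}(z_1)$ preserves $r_2$ and $r_3$. Its time-one map acts on $z_1$ by the rescaled $\phi_H$. For $i=2,3$, it moves $z_i$ along the flow of $r_i$ for the time
\[
\frac{\partial s}{\partial r_i}\,A_H\big(z_1/\sqrt s\big),\qquad\text{where }A_H(z)=\int_0^1\big(H_t-dH_t(Z)\big)(\phi_H^t(z))\,dt
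\]
and $Z=z/2$ is the Liouville field of $\C$.

(b) Write $\psi=\phi_K$. Multiply $K^{(s)}(z_1)$ by a compactly supported function of $(r_2,r_3)$ which equals $1$ for $r_2\leqslant a_2$, $r_3\leqslant a_3$. Its time-one map $\Psi$ satisfies $\widehat F^1=\widehat f^{\,1}\circ\Psi$.

(c) By Cartan's formula, $A_H$ is the compactly supported primitive of $\phi_H^*(\iota_Z\omega)-\iota_Z\omega$. Under composition these primitives add along orbits, and the primitive for the identity is zero. So $\prod\phi_{\widehat H_i^1}$ is the identity on the invariant set $\Omega=\{r_2\leqslant a_2-2\delta,\ r_3\leqslant a_3-2\delta\}$, on which $\kappa=1$ and $d\kappa=0$.

The product of the time-one maps of the Hamiltonians $\kappa H_i^{(\delta)}(z_1)$ is also the identity on $\Omega$. Outside $\Omega$ we have $s=\delta$, so the two products agree there too. Finally, $\|\kappa H_i^{(\delta)}\|\leqslant\delta\|H_i\|$.
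\end{proof}

\subsection{Proof of Theorem \ref{t:key}}

Put
\[
E_{\mathbf a}=(S_{a_1}-R_{a_1})\otimes\chi_{a_2}\otimes\chi_{a_3}-\chi_{a_1}\otimes R_{a_2}\otimes\chi_{a_3}-\chi_{a_1}\otimes\chi_{a_2}\otimes R_{a_3},
\]
and let $\mu$ be the measure $m_1(a_1)m_2(a_2)m_3(a_3)\,d\mathbf a$. We must show that the continuous function $E=\int E_{\mathbf a}\,d\mu$ satisfies $E\succeq0$.

Take $F_1,F_2,F_3$ from Lemma \ref{l:pillow}, and define elements of $\Ham(P_{\mathbf a})$ by
\[
\phi=\prod_{j=1}^3\phi_{\widehat F_2^j}^{-1},\qquad\psi=\prod_{j=1}^3\phi_{\widehat F_1^j}^{-1},\qquad\theta=\prod_{j=1}^3\phi_{\widehat F_3^j}.
\]
We have $\phi_{F_1}\phi_{F_2}\phi_{F_3}\phi_K=\Id$ for some $K$ with $\|K\|=O(\delta)$. By Lemma \ref{l:lift}(a) and (c), the map $(\phi\psi)^{-1}\theta$ is generated by a Hamiltonian of norm $O(\delta)$. So $(\phi\psi)^N$ differs from $\theta^N$ by a map generated by a Hamiltonian of norm $O(N\delta)$. The map $(\psi\phi)^N$ is conjugate to $(\phi\psi)^N$.

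Substitute this in \eqref{e:swap}. By Lemma \ref{l:lift}(a) and (b), every power of $\phi$, $\psi$ or $\theta$ is a product of three conjugates of time-one maps of toric functions. The function $G_1$ is a sum of two functions with disjoint supports, each with model $\rho_{a_1}^\delta\otimes\chi^\delta_{a_2}\otimes\chi^\delta_{a_3}$. Removing all the conjugations costs a bounded number of commutators. By Lemmas \ref{l:comm} and \ref{l:swap}, we conclude that
\begin{equation}\label{e:cell}
\phi_{2NE_{\mathbf a}^\delta}\text{ is generated by a Hamiltonian with values in }[-C(N\delta+1),\,C(N+1)],
\end{equation}
where $E_{\mathbf a}^\delta$ is the smooth toric function
\[
E_{\mathbf a}^\delta=G_0-2\rho_{a_1}^\delta\otimes\chi^\delta_{a_2}\otimes\chi^\delta_{a_3}+\sum_{j=1}^3\big(\widehat f_1^{\,j}+\widehat f_2^{\,j}+\widehat f_3^{\,j}\big).
\]

The functions $E_{\mathbf a}^\delta$ are uniformly bounded, and $f_1+f_2+f_3$ is within $O(\delta)$ of $3q-\rho_1$. Suppose that $|a_j'-a_j|\leqslant\delta$ for all $j$. Then $|E_{\mathbf a}^\delta(r)-E_{\mathbf a'}(r)|\leqslant C\delta$, unless $|r_j-a_j'|\leqslant5\delta$ for some $j$. For fixed $r$, these exceptional $\mathbf a'$ have $\mu$-measure $O(\delta)$.

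Let $T$ be large and $\delta=T^{-1/6}$. Cover the support of $\mu$ by $O(\delta^{-3})$ grid cubes of side $\delta$. For each cube, let $\mathbf a$ be a corner, and let $N_{\mathbf a}$ be the integer part of $T/2$ times its $\mu$-measure. By the previous paragraph,
\[
\Big\|\sum_{\mathbf a}2N_{\mathbf a}E_{\mathbf a}^\delta-TE\Big\|=O(T\delta+\delta^{-3})=O(T^{5/6}).
\]
By \eqref{e:cell}, the time-one map of $\sum_{\mathbf a}2N_{\mathbf a}E_{\mathbf a}^\delta$ is generated by a Hamiltonian with values in $[-CT^{5/6},CT]$. Hence $E\succeq0$.\qed

\end{document}
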